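# Spirals, hulls, and a Stein long $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a pseudoconvex Runge domain in $\mathbb C^2$ that is an increasing union of Fatou–Bieberbach domains but is not biholomorphic to $\mathbb C^2$. Thus a Stein long $\mathbb C^2$ need not be $\mathbb C^2$, which answers a question of Boc Thaler and Forstnerič. The domain is assembled from thin tubes around exponential spirals.

## 1. Introduction

A complex surface is a *long $\mathbb C^2$* if it is an increasing union of open sets biholomorphic to $\mathbb C^2$. Whether such a surface must itself be $\mathbb C^2$ was a classical case of the union problem [BFGK95, Problem 4.3.3]. Wold showed that the answer is yes if each open set is Runge in the next, but no in general [Wol10]. His counterexample is built from non-Runge *Fatou–Bieberbach domains*, i.e., proper subdomains of $\mathbb C^2$ biholomorphic to $\mathbb C^2$; see [Wol08] and, for recent extensions, [HKR26]. Boc Thaler and Forstnerič later produced a continuum of distinct examples with no nonconstant holomorphic functions [BF16].

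All of these surfaces differ from $\mathbb C^2$ because they fail to be Stein. This paper addresses the Stein case.

**1.1 Stein unions of Fatou–Bieberbach domains.** Boc Thaler and Forstnerič asked whether a long $\mathbb C^n$ can be Stein without being $\mathbb C^n$. They also asked whether a long $\mathbb C^n$ exhausted by Runge images of balls must be $\mathbb C^n$. These are Problems (C) and (C′) of [BF16]; see also [FK22, §7]. We settle both in dimension two.

**Theorem A.** *There is a pseudoconvex Runge domain $\Omega\subset\mathbb C^2$ that is an increasing union of Fatou–Bieberbach domains but is not biholomorphic to $\mathbb C^2$. It is exhausted by Runge images of balls, yet no Runge subdomain of $\Omega$ is biholomorphic to $\mathbb C^2$.*

The example also bears on the problem of recognizing Euclidean space among Oka manifolds. An, Du, Guo, Wang, and Xie exhibited a Stein Oka manifold that is diffeomorphic to $\mathbb R^8$ but not biholomorphic to $\mathbb C^4$, using symplectic homology [ADGWX26, Proposition 8.8]. In dimension two, Fornæss distinguished certain increasing unions of balls from $\mathbb C^2$ using bounded plurisubharmonic functions [For04]; see [BT26] for recent work on unions that have none. Our domain has no such functions either.

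**Corollary B.** *The domain $\Omega$ is a Stein Oka surface that is diffeomorphic to $\mathbb R^4$ but not biholomorphic to $\mathbb C^2$. Every plurisubharmonic function on $\Omega$ that is bounded above is constant, and $\Omega$ does not have the density property.*

**1.2 From spirals to hulls.** We build $\Omega$ as a direct limit of bidisks, each embedded in the next as a very thin tube around a tightly wound spiral. The embeddings are limits of injective entire maps, which makes the limit a long $\mathbb C^2$. They are also Runge, which makes it Stein.

Now suppose that a large embedded ball begins inside one of these tubes. We show that injectivity forces the ball to keep following the spiral, provided that its first coordinate satisfies a suitable bound. No bound on the second coordinate is needed, and this is what allows the argument to be iterated. We then show that a ball which follows the spiral too far is not Runge.

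The second step adapts the idea, due to Stolzenberg [Sto66] and Wold [Wol08], of forcing a polynomial hull to meet an omitted line. Here it must be carried out for a tube over which we have very little control. The final descent through the bidisks is modeled on Rosay and Rudin's construction of unavoidable sets [RR88].

*Organization.* In §2, we introduce the spiral maps. The two steps above rest on a lifting result, proved in §3, and a hull estimate, proved in §4. We combine them into a single building block in §5 and prove Theorem A and Corollary B in §6.

*Conventions.* We write $B_r\subset\mathbb C^2$ and $\Delta_r\subset \mathbb C$ for the open ball and disk of radius $r$ about the origin. *Bidisks* are closed and centered at the origin. The first coordinate of a map $F$ to $\mathbb C^2$ is $z\circ F$. An *embedding* is an injective holomorphic map, and families of embeddings carry the topology of locally uniform convergence.

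## 2. Spiral maps

**2.1 Runge embeddings.** An embedding $F$ of a domain $U\subset\mathbb C^2$ into a complex surface $X$ is *Runge* if $F^{-1}$ is a locally uniform limit on $F(U)$ of holomorphic maps $X\to\mathbb C^2$. For convex $U$, this says that $F(U)$ is a Runge domain in $X$. Restrictions and compositions of Runge embeddings are Runge. We use two further facts.

- **(R1)** If $F:B_r\to\mathbb C^2$ is a Runge embedding, then $F(B_r)$ contains the polynomial hull of each of its compact subsets [Hör90, Theorem 2.7.3].
- **(R2)** If $\theta:\mathbb C^2\to\mathbb C^2$ is entire and $\theta\circ F$ is a Runge embedding, then so is $F$. This is immediate from the definition.

We also need the following classical results.

**Theorem 2.1** ([AL92], [RR88])**.** *Every Runge embedding of a convex domain into $\mathbb C^2$ is a locally uniform limit of automorphisms of $\mathbb C^2$. The basin of an attracting fixed point of an automorphism of $\mathbb C^2$ is biholomorphic to $\mathbb C^2$.*

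**2.2 The maps.** Fix real numbers $T\ge1$ and $N\ge2$ and positive integers $m$ and $K$. Let $g$ be an entire function with period $p=2\pi i/m$. The associated *spiral map* is
$$E(z,w)=\left(e^{mz},\ z+g(z)+e^{-K(N+iz/T)}\,w\right).$$
It is a universal covering of $\mathbb C^*\times\mathbb C$. The coefficient of $w$ has modulus $e^{-K(N-\operatorname{Im}z/T)}$, which lies between $e^{-K(N+1)}$ and $e^{-K(N-1)}$ when $|z|\le T$.

**Lemma 2.2.** *Fix $T,N,m$ and a bidisk $P\subset\{|z|<T\}$. The following hold for large $K$.*

(a) *For every $g$, the map $E$ is a uniform limit on $P$ of embeddings $\mathbb C^2\to\mathbb C^2$.*

(b) *If $g=0$, then $E$ is a Runge embedding on a neighborhood of $P$. If $m$ divides $K$ and $g(z)=e^{-K(z+b)}$ with $b>1$, then $E$ is a Runge embedding on a neighborhood of $P\cap\{|z|\le b-1\}$.*

*Proof.* Consider the automorphisms
$$O_g(z,w)=\big(z,\,g(z)+e^{-K(N+iz/T)}w\big),\quad S(z,w)=(w,z+w),\quad S'(x,y)=(xe^{my},y),$$
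and the map $L(u,v)=(e^{-mu},v)$. Then $E=S'\circ L\circ S\circ O_g$. By Runge's theorem, $L$ is a Runge embedding on $\{|u|<1/m\}$. For large $K$, the map $S\circ O_g$ sends the compact sets in (b) into this region, which proves (b).

For (a), write $g(z)=\tilde g(e^{mz})$ and let $G(x,y)=(x,y+\tilde g(x))$. Then
$$E=G\circ S'\circ L\circ S\circ O_0,$$
and $G\circ S'$ is an automorphism of $\mathbb C^*\times\mathbb C$. The automorphism
$$(x,y)\mapsto\left(xe^y,\ \tfrac14y-\tfrac54(xe^y-1)\right)$$
preserves $\{x=0\}$ and fixes $(1,0)$ with eigenvalues $\pm i/2$. Its basin is therefore the image of an embedding $\Psi:\mathbb C^2\to\mathbb C^*\times\mathbb C$. After dilating the second coordinate, we may assume that this image contains $L(U)$, where $U=\Delta_\eta\times\Delta_{T+1}$ and $0<\eta<1/m$ is small.

By (R2) and Theorem 2.1, $\Psi^{-1}\circ L$ is a limit of automorphisms on $U$. Hence $L|_U$ is a limit of embeddings $\mathbb C^2\to\mathbb C^*\times\mathbb C$. Since $S\circ O_0(P)\subset U$ for large $K$, part (a) follows. ∎

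## 3. Lifting embeddings through a spiral

The goal of this section is to show that an embedded ball that begins inside a spiral tube cannot meet the line $\{z=0\}$.

**Proposition 3.1.** *Fix $T$, $N$, radii $0<s<r'<r\le 1$, and a compact family $\mathcal K$ of embeddings $B_s\to\{|z|\le T\}$. The following holds if $m$ is large and then $K$ is large, for every choice of $g$.*

*Let $F:B_r\to\{|z|\le e^{2mT}\}$ be an embedding with $F=E\circ F_0$ on $B_s$ for some $F_0\in\mathcal K$. Then $F_0$ extends to an embedding of $B_{r'}$ satisfying $F=E\circ F_0$ and $\operatorname{Re}(z\circ F_0)\le2T$.*

We will study $F$ along *test disks*
$$\varphi(t)=tq+\eta\,t(1-t)\,\mathbf e,\qquad s\le|q|\le r',\quad |\mathbf e|=1.$$
For small $\eta,\delta>0$ depending only on the radii, each such $\varphi$ embeds $\Delta_{1+8\delta}$ into $B_{(r+r')/2}$, with $\varphi(0)=0$ and $\varphi(1)=q$. Given $q$ and a linear functional $\ell$, we can choose $\mathbf e$ so that $|\ell(\varphi'(0))|\ge\eta\|\ell\|$.

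*Proof of Proposition 3.1.* Since $E$ is a covering of $\mathbb C^*\times\mathbb C$, it suffices to show that $z\circ F$ has no zeros in $B_{r'}$. The positive constants $c,c_0,C$ below depend only on $T$, $\mathcal K$, and the radii.

Fix a large $m$, and suppose that there are counterexamples $F_K=(f_K,y_K)$ along a sequence $K\to\infty$. After passing to a subsequence, the corresponding elements of $\mathcal K$ converge to some $F_0\in\mathcal K$, and $f_K$ converges on $B_r$ to a function $f$. We have $f=e^{mh}$ on $B_s$, where $h=z\circ F_0$. Moreover, $f(q)=0$ for some $q$ with $s\le|q|\le r'$.

Since $\|dh(0)\|\ge c$, there is a test disk $\varphi$ through $q$ with $|(h\circ\varphi)'(0)|\ge c$. We write $f(t)$ for $f(\varphi(t))$, and similarly for $h$, $f_K$, $y_K$, and $J_K=\det dF_K$. Choose $c_0$ so that $\varphi(\Delta_{2c_0})\subset B_{s/2}$ and $h$ is univalent on $\Delta_{2c_0}$ with $c\le|h'|\le C$.

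Let $Z$ be the irreducible component of
$$\{(t,t')\in\Delta_{1+8\delta}^2: f(t)=f(t')\}$$
that contains the graph over $\Delta_{c_0}$ defined by $h(t')=h(t)+p$. Let $Z^\circ\subset Z$ be the subset where $f(t)f'(t)f'(t')\ne0$. It is a connected Riemann surface that misses the diagonal, and $Z\setminus Z^\circ$ is discrete.

*Step 1: Two harmonic functions on $Z^\circ$.* Near any point of $Z^\circ$, and for large $K$, the equation $f_K(t'_K)=f_K(t)$ has a unique solution $t'_K$ close to $t'$. It depends holomorphically on $t$. Since $F_K$ is injective, the functions
$$u_K=\frac1K\log\left|\frac{y_K(t'_K)-y_K(t)}{J_K(t)}\right|,\qquad \tilde u_K=\frac1K\log\left|\frac{y_K(t'_K)-y_K(t)}{J_K(t'_K)}\right|$$
are defined and harmonic on any given relatively compact domain in $Z^\circ$ once $K$ is large.

These functions are locally uniformly bounded below. To see this, consider the vector fields $(-\partial_2f_K,\partial_1f_K)$ on $B_r$. They converge to a field that does not vanish at $\varphi(t)$. So there is a locally uniform $\varepsilon>0$ such that the flow line through $\varphi(t)$ is embedded for times in $\Delta_\varepsilon$ and misses $\varphi(t'_K)$. The function $f_K$ is constant on this disk. Hence $y_K$ is univalent there and omits the value $y_K(t'_K)$. Its derivative at the center is $J_K(t)$, so Koebe's theorem gives
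$$|y_K(t'_K)-y_K(t)|\ge\varepsilon|J_K(t)|/4 .$$
The same argument applies with the two points exchanged.

Now consider a point of $Z\cap\Delta_{2c_0}^2$. It lies in $Z^\circ$ and satisfies $h(t')=h(t)+kp$ for an integer $k\neq0$. The formula for $E$ gives $y_K(t'_K)-y_K(t)\to kp$, and therefore
$$u_K\to N-\operatorname{Im}h(t)/T,\qquad \tilde u_K\to N-\operatorname{Im}h(t')/T.\tag{1}$$
By Harnack's inequality and unique continuation, $u_K$ and $\tilde u_K$ converge locally uniformly on $Z^\circ$ to harmonic functions $u$ and $\tilde u$. Taking $k=1$ in (1) and continuing, we find that
$$u-\tilde u=\frac{2\pi}{mT},\qquad du=-\frac{d\arg f(t)}{mT}\qquad\text{on }Z^\circ.\tag{2}$$
Comparing with (1) shows that every point of $Z\cap\Delta^2_{2c_0}$ has $k=1$.

It also follows that $Z$ misses the diagonal. Suppose that $(t_0,t_0)\in Z$, and write $f=f(t_0)+\zeta^k$ in a local coordinate $\zeta$. Then $Z$ contains a branch $\zeta'=\omega\zeta$ with $\omega^k=1$. This yields a cycle of points $t_1,\dots,t_k,t_{k+1}=t_1$ with $(t_i,t_{i+1})\in Z^\circ$. Let $t_{i,K}$ be the solution of $f_K=f(t_1)$ near $t_i$. The numbers
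$$\frac1K\log\left|\frac{J_K(t_{i+1,K})}{J_K(t_{i,K})}\right|$$
sum to zero. But each tends to $2\pi/(mT)$ by (2), a contradiction.

*Step 2: The sheets of $Z$ near the diagonal.* For $t\in\Delta_{1+7\delta}$, list the distances $|t'-t|$ with $(t,t')\in Z$, counted with the multiplicity of the first projection. Add two copies of $\delta$ to the list, and let $d_1(t)\le d_2(t)$ be the two smallest entries. The functions
$$v_1=-\log(md_1),\qquad v_2=-\log(m^2d_1d_2)$$
are continuous. Away from a discrete set they are locally maxima of finitely many harmonic functions, so they are subharmonic.

We claim that $v_1\le C$ on $\Delta_{1+3\delta}$. We have $|f'|\le e^{Cm}$ on $\Delta_{1+7\delta}$ and $|f'(0)|\ge e^{-Cm}$. By the Poisson–Jensen formula, $f'$ has at most $Cm$ zeros $a_i$ in $\Delta_{1+6\delta}$, and
$$\left|\frac{f''(t)}{f'(t)}\right|\le\Lambda(t):=Cm+\sum_i\frac1{|t-a_i|}\qquad\text{on }\Delta_{1+5\delta}.$$
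Let $t\in\Delta_{1+4\delta}$. On the disk of radius $1/(4\Lambda(t))$ about $t$ we have $|f''/f'|\le2\Lambda(t)$. There $\arg f'$ stays within $1/2$ of its central value, so $f$ is injective. Thus $e^{v_1}\le4\Lambda/m$ on $\Delta_{1+4\delta}$. The right side has area integral at most $C$, and the claim follows from the sub-mean value inequality.

In particular, $v_2\le 2v_1\le C$ on $\Delta_{1+3\delta}$. On $\Delta_{c_0}$, Step 1 gives $d_1\le C/m$ and $d_2\ge\min(c_0,\delta)$. So $v_1(0)\ge-C$, while $v_2\le C-\log m$ on $\Delta_{c_0}$. The three circles theorem now gives
$$v_2\le C-c\log m\qquad\text{on }\Delta_{1+\delta}.\tag{3}$$

*Step 3: A closed loop.* By the Riesz decomposition and our two bounds on $v_1$, there is a positive measure $\nu$ of mass at most $C$ on $\Delta_{1+2\delta}$ such that
$$\min_{|t|=\rho}v_1\ge-C+\int\log\big|\rho-|a|\big|\,d\nu(a),\qquad 1<\rho<1+\delta.$$
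Integrating in $\rho$, we see that this minimum is at least $-C$ for a set of radii of positive measure. Choose such a radius so that no point of $Z\setminus Z^\circ$ has $|t|=\rho$ and $|t'-t|\le\delta$; this excludes only finitely many radii.

On the circle $|t|=\rho$ we have $d_1\le C/m$, and then (3) gives $d_2\ge m^{c-1}/C$. Since $m$ is large, $d_1<d_2$. Each $t$ on the circle therefore has a unique nearest $t'$ with $(t,t')\in Z$, and these pairs form a closed loop in $Z^\circ$. Integrating (2) around this loop shows that $f$ has winding number zero on $|t|=\rho$. This contradicts $f(1)=0$. ∎

## 4. Tubes with large hulls

We next consider a tube around a curve $\zeta\mapsto(e^{m\zeta},y(\zeta))$. We assume that $y$ is close to $\zeta+e^{-K(\zeta+b)}$ on a narrow band, and we impose no growth condition elsewhere.

**Proposition 4.1.** *Fix constants*
$$0<\delta\le1,\qquad b\ge3,\qquad H\ge100b,\qquad M\ge10^7H^2,\qquad C_0\ge1,$$
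*and a positive integer $m$ such that $p=2\pi i/m$ satisfies $|p|\le\delta/10$. The following holds for large $K$.*

*Let $v\in[-C_0,C_0]$, and let $y$ be holomorphic on $\{|\zeta-iv|<M+1\}$ with*
$$\big|y(\zeta)-\zeta-e^{-K(\zeta+b)}\big|\le C_0e^{-3bK}\qquad\text{whenever }|\operatorname{Re}\zeta|\le2\delta.\tag{4}$$
*Suppose that $a(\zeta)=y(\zeta+p)-y(\zeta)$ does not vanish for $|\zeta-iv|\le M$. Then $(0,0)$ lies in the polynomial hull of*
$$\Sigma=\bigcup_{j=0,1}\left\{(e^{m\zeta},Y):\ |\zeta-iv|\le M,\ \ |Y-y(\zeta+jp)|\le e^{-(H-3)K}|a(\zeta)|\right\}.$$

We will find a bidisk $U$ for which any bound on a polynomial over $U$ can be improved using its bound on $\Sigma$.

*Proof.* The symbols $o(1)$ and $O(1)$ refer to $K\to\infty$ and are uniform in $v$ and $y$. On the band $|\operatorname{Re}\zeta|\le 2\delta$ we have $y=O(1)$ and $a=p+o(1)$. Set $\zeta_0=iv-\delta$ and
$$\alpha=\frac1K\log\left|\frac ap\right|,\qquad\beta_j(\zeta)=\frac1K\log^+|y(\zeta+jp)|\quad(j=0,1).$$

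*Step 1: Growth to the left of the band.* Let $G$ be the component containing $\zeta_0$ of the set
$$\{\operatorname{Re}\zeta<0,\ \ |\zeta-iv|<H,\ \ \beta_0<H,\ \ \beta_1<H,\ \ \alpha>-H\}.$$
It contains the disk of radius $\delta$ about $\zeta_0$, and it is simply connected by the maximum principle. Let $\omega$ be its harmonic measure at $\zeta_0$, and put
$$\Gamma=\partial G\cap\{\operatorname{Re}\zeta<0\},\qquad I=\int_\Gamma\max(\beta_0,\beta_1)\,d\omega .$$

The harmonic function $\alpha$ is $o(1)$ on the band, so $\int_\Gamma\alpha\,d\omega=o(1)$. Since $\alpha\le\max(\beta_0,\beta_1)+o(1)$, it follows that $H\omega(\alpha=-H)\le I+o(1)$. We also have $H\omega(\max(\beta_0,\beta_1)=H)\le I$, and comparison with the half-disk gives $H\omega(|\zeta-iv|=H)\le2\delta$. These three sets cover $\Gamma$, so
$$H\omega(\Gamma)\le2I+2\delta+o(1).$$

By (4), the subharmonic function $K^{-1}\log|y-\zeta|+\operatorname{Re}\zeta+b$ is $o(1)$ on the band. Since $\int_\Gamma\operatorname{Re}\zeta\,d\omega=-\delta$, the sub-mean value inequality at $\zeta_0$ gives
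$$I\ge\delta-b\,\omega(\Gamma)-o(1).$$
Because $H\ge100b$, the last two inequalities imply that, for large $K$,
$$I\ge\delta/2,\qquad H\omega(\Gamma)\le5I.\tag{5}$$

*Step 2: A family of lemniscates.* Choose $j$ with $\int_\Gamma\beta_j\,d\omega\ge I/2$. Write $\beta=\beta_j$ and $y_*(\zeta)=y(\zeta+jp)$. Fix an integer $n$ with $10^4H+2\le n\le2\cdot10^4H$, and set $\eta=2H/(n-2)\le2\cdot10^{-4}$. By averaging, there is a $\lambda\in[1,2]$ with
$$\omega(|\beta-\lambda|\le2\eta)\le4\eta\,\omega(\Gamma).$$
Define $U=\{(x,Y):|x|\le1,\ |Y|\le2e^{\lambda K}\}$.

Let $\Phi(s)$ be the continuous function that equals $0$ for $s\le-\eta$, equals $-2H$ on $[0,\eta]$, equals $s$ for $s\ge2\eta$, and is affine on the two remaining intervals. Then
$$s^+-3H\,\mathbf 1_{\{|s|\le2\eta\}}\le\Phi(s)\le s^+,\qquad \Phi(s)-(n-1)s\le-2H\ \text{ for }s>0.$$
Let $\gamma$ be the harmonic function on $G$ with boundary values $\Phi(\beta-\lambda)$. By Harnack's inequality, the harmonic measure at each point of the segment $[\zeta_0,\zeta_0+p]$ lies between $\omega/2$ and $2\omega$. On this segment, (5) therefore gives
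$$\gamma\ge\tfrac12\left(\tfrac12I-2\omega(\Gamma)\right)-24\eta H\omega(\Gamma)\ge I/5\ge\delta/10.\tag{6}$$

For $\zeta\in\overline G$, consider the filled lemniscate
$$L_\zeta=\left\{Y:\ |Y|^{n-1}|Y-y_*(\zeta)|\le2^{-n}e^{K(n\lambda+\gamma(\zeta))}\right\}.$$
We claim that $\{e^{m\zeta}\}\times L_\zeta\subset U\cup\Sigma$ for $\zeta\in\partial G$. Let $Y\in L_\zeta$ and $s=\beta(\zeta)-\lambda$. There are three cases.

- If $s\le0$, then $|y_*|\le e^{\lambda K}$ and $\gamma\le0$, so $|Y|\le2e^{\lambda K}$.
- If $s>0$ and $|Y-y_*|\ge|y_*|/2$, then $|Y|^{n-1}\le e^{K((n-1)\lambda+\Phi(s)-s)}$, so $|Y|\le e^{\lambda K}$.
- If $s>0$ and $|Y|\ge|y_*|/2$, then
$$|Y-y_*|\le e^{K(\lambda+\Phi(s)-(n-1)s)}\le e^{K(2-2H)}\le e^{-(H-3)K}|a|,$$
since $|a|\ge|p|e^{-HK}$ on $\overline G$.

This proves the claim.

Now let $\Pi$ be a polynomial with $|\Pi|\le1$ on $\Sigma$, and set $\mu=\log^+\max_U|\Pi|$. Write $2^{-n}e^{K(n\lambda+\gamma)}=|\psi|$ with $\psi$ holomorphic on $G$. The lemniscates are swept out by the complex curves $Y^{n-1}(Y-y_*(\zeta))=c\,\psi(\zeta)$ with $|c|\le1$. The maximum principle on these curves gives $|\Pi(e^{m\zeta},Y)|\le e^\mu$ for all $\zeta\in G$ and $Y\in L_\zeta$.

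Put $\kappa=\delta/(20n)$. On the segment $[\zeta_0,\zeta_0+p]$ we have $y_*=O(1)$, so by (6) the set $L_\zeta$ contains $\{|Y|\le e^{K(\lambda+\kappa)}\}$. Along the segment, $e^{m\zeta}$ traces a full circle. Thus
$$|\Pi(x,Y)|\le e^\mu\qquad\text{for }|x|=e^{-m\delta},\ |Y|\le e^{K(\lambda+\kappa)}.\tag{7}$$

*Step 3: Returning to $U$.* Expand
$$\Pi\big(e^{m\zeta},\,y(\zeta)+\tau a(\zeta)\big)=\sum_kq_k(\zeta)\tau^k$$
on the half-disk $\{\operatorname{Re}\zeta\ge-\delta,\ |\zeta-\zeta_0|\le M/2\}$. The bound on $\Sigma$ and Cauchy's estimates give $|q_k|\le e^{k(H-3)K}$ throughout. On the diameter we have $y=O(1)$ and $|a|\le1/2$, so (7) gives $|q_k|\le e^{\mu-kK(\lambda+\kappa)}$.

At points of the segment $[iv,iv+p]$, the harmonic measure $\varepsilon$ of the circular arc satisfies $\varepsilon_0\le\varepsilon\le3\delta/M$, where $\varepsilon_0>0$ is independent of $\Pi$. Our assumption on $M$ ensures that $\varepsilon H\le\kappa/2$. Since $\lambda+\kappa\le 3$, the two constants theorem gives
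$$\log|q_k|\le(1-\varepsilon_0)\mu-kK(\lambda+\kappa/2)\qquad\text{on }[iv,iv+p].$$

Each point of $U$ with $|x|=1$ corresponds to some $\zeta$ in this segment and some $\tau=O(e^{\lambda K})$. Summing over $k$, we obtain
$$\mu\le(1-\varepsilon_0)\mu+\log2$$
once $K$ is large, independently of $\Pi$. Hence $\mu\le\varepsilon_0^{-1}\log 2$. Applying this to all powers of $\Pi$ gives $\mu=0$. So $U$ lies in the polynomial hull of $\Sigma$. ∎

## 5. The building block

We now compose two spiral maps to obtain the transition maps for our direct limit. It is essential that the constant $C_*$ below depend only on the radii.

**Proposition 5.1.** *For $0<r'<r\le1$ there is a constant $C_*=C_*(r',r)\ge1$ with the following property. Let $Q\subset P$ be bidisks, where $Q$ has first radius $A\ge1$. Let $\mathcal K$ be a compact family of embeddings $B_s\to Q$ with $0<s<r'$, and let $C'\ge1$. Then there are an entire map $\theta:\mathbb C^2\to\mathbb C^2$ and a number $A'\ge1$ such that:*

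(a) *$\theta(P)\subset\{|z|<A'/4\}$.*

(b) *$\theta$ is a Runge embedding on a neighborhood of $Q$, and it is a uniform limit on $P$ of embeddings $\mathbb C^2\to\mathbb C^2$.*

(c) *If $F:B_r\to\{|z|\le C'A'\}$ is a Runge embedding with $F=\theta\circ F_0$ on $B_s$ for some $F_0\in\mathcal K$, then $F_0$ extends to a Runge embedding $B_{r'}\to\{|z|\le C_*A\}$.*

*Proof.* Take equally spaced radii $r'<r_4<r_3<r_2<r_1<r$, and choose $T_1$ with $P\subset\{|z|<T_1\}$. Call a constant *structural* if it depends only on the radii, $Q$, $T_1$, and $\mathcal K$. We choose large integers $m_1,K_1,m_2,K$ in this order, each large in terms of its predecessors, with $K$ divisible by $m_2$. Set
$$T_2=e^{m_1T_1},\qquad b=e^{m_1(A+1)},\qquad N=1+3b/\vartheta,\qquad A'=4e^{m_2T_2},$$
where $\vartheta\in(0,1)$ is a structural constant specified in the proof of Lemma 5.2. Define $\theta=E_2\circ E_1$, where
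$$\begin{aligned}E_1(z,w)&=\left(e^{m_1z},\ z+e^{-K_1(2+iz/T_1)}w\right),\\ E_2(z,w)&=\left(e^{m_2z},\ z+e^{-K(z+b)}+e^{-K(N+iz/T_2)}w\right).\end{aligned}$$
The set $E_1(P)$ lies in the interior of a bidisk contained in $\{|z|<T_2\}$, and $E_1(Q)\subset\{|z|<b-1\}$. This gives (a), and (b) follows from Lemma 2.2.

Let $F$ be as in (c). Since $C'A'\le e^{2m_2T_2}$, Proposition 3.1 applies to $E_2$ and the family $E_1\circ\mathcal K$. It extends $F_1=E_1\circ F_0$ to an embedding of $B_{r_1}$ with $F=E_2\circ F_1$ and $\operatorname{Re}(z\circ F_1)\le2T_2$.

By the Borel–Carathéodory inequality, $|z\circ F_1|$ is bounded on $B_{r_2}$ by a structural multiple of $T_2$, hence by $T_2^2=e^{2m_1T_1}$. A second application of Proposition 3.1 extends $F_0$ to $B_{r_3}$, with $F_1=E_1\circ F_0$. The function $h=z\circ F_0$ satisfies
$$\operatorname{Re}h\le2T_1\qquad\text{on }B_{r_3}.\tag{8}$$

Lemma 5.2 below improves this to $\operatorname{Re}h\le2A+3$ on $B_{r_4}$. Since $|h(0)|\le A$, the Borel–Carathéodory inequality then gives $|h|\le C_*A$ on $B_{r'}$. Finally, $F_0$ is Runge by (R2). ∎

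It remains to prove the improved bound. This is where we use the Runge property of $F$ in an essential way.

**Lemma 5.2.** *In the situation above, $\operatorname{Re}h\le2A+3$ on $B_{r_4}$.*

*Proof.* Suppose that $\operatorname{Re}h(q)>2A+3$ for some $q\in B_{r_4}$. Then $|q|\ge s$. Choose a test disk $\varphi$ through $q$ for the radii $s<r_4<r_3$, using the functional $dh(0)$. As before, we regard $h$ and the components of $F=(x,y)$ as functions of $t$. Put $\zeta=e^{m_1h}$, so that $x=e^{m_2\zeta}$, and put $p=2\pi i/m_2$. Constants implicit in $O(\cdot)$ may depend on $m_1,K_1,m_2$, but not on $K$ or $F$.

*Step 1: Neighboring sheets.* By (8), the functions $h\circ\varphi$ lie in a structural compact family whose members have nonzero derivative at $0$. For each member, we can join $0$ to a point near $1$ by a path avoiding the critical points, and the same path works for nearby members. So one of finitely many structural chains of overlapping disks $D_0,\dots,D_\ell$ has the following properties:

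- $h$ is univalent on each concentric enlargement $4D_i$, with structural upper and lower bounds on $|h'|$;
- $D_0$ is centered at $0$, and $\varphi(4D_0)\subset B_{s/2}$;
- $\operatorname{Re}h\ge2A+5/2$ at the center $t_*$ of $D_\ell$.

Let $W=\bigcup2D_i$ and $W'=\bigcup3D_i$. Since $m_1$ is large and $m_2$ is much larger, there are holomorphic maps $\sigma$ and $\tau$ close to the identity, defined on a structural neighborhood of $\overline{W'}$, with
$$h\circ\sigma=h+2\pi i/m_1,\qquad\zeta\circ\tau=\zeta+p.$$
They commute, and they preserve both $x$ and $e^{-K(\zeta+b)}$.

For $t\in W'$, the points $t,\tau t,\tau^2t,\sigma^{\pm1}t$ are distinct and have the same value of $x$. Their values of $y$ are therefore distinct. Thus $a=y\circ\tau-y$ has no zeros, and each of the functions
$$\lambda_0=\frac{a\circ\tau-a}{a},\qquad\lambda_\pm=\frac{y\circ\sigma^{\pm1}-y}{a}$$
omits two values on $W'$. Namely, $\lambda_0$ omits $-1$ and $-2$, while $\lambda_\pm$ omit $0$ and $1$.

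Consider the remainder $R=y-\zeta-e^{-K(\zeta+b)}$. It satisfies
$$a=p+R\circ\tau-R,\qquad a\circ\tau=(1+\lambda_0)a,\qquad R\circ\sigma^{\pm1}=R+\lambda_\pm a.\tag{9}$$
On $4D_0$, the formula for $E_2$ gives $R=O(e^{-(N-1)K})$. So $\lambda_0$ and $\lambda_\pm$ are $O(e^{-(N-1)K})$ on $D_0$. By Schottky's theorem they are uniformly bounded on compact subsets of $W'$. The two constants theorem then provides a structural $\vartheta\in(0,1)$ such that
$$\lambda_0,\lambda_\pm=O\big(e^{-\vartheta(N-1)K}\big)=O\big(e^{-3bK}\big)\qquad\text{on }W.\tag{10}$$
This is the constant $\vartheta$ used to define $N$. It depends only on the finitely many chains.

*Step 2: Propagating the remainder estimate.* Suppose that $R(t)$ and $R(\tau t)$ are $O(e^{-3bK})$ at a point $t\in\bigcup\frac32D_i$. Then $a(t)=O(1)$. By (9) and (10), the same pair of estimates holds at $\tau^{\pm1}t$ and at $\sigma^{\pm1}t$, with a larger implicit constant.

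Let $C$ be a structural bound for $|h|$ on the test disk, and set $\delta=e^{-Cm_1}/4$, so that $|\zeta|\ge4\delta$. For real $u$ with $|u|\le2\delta$, the set
$$\Gamma_u=\{t:\operatorname{Re}\zeta(t)=u,\ \operatorname{Im}\zeta(t)>0\}$$
is preserved by $\sigma^{\pm1}$ and $\tau^{\pm1}$. On $\Gamma_u$, the imaginary part of the local coordinate $m_1h$ is within $\pi/6$ of $\pi/2$ modulo $2\pi$. The maps $\sigma^{\pm1}$ shift this imaginary part by $\pm2\pi$. The maps $\tau^{\pm1}$ raise or lower the real part by an amount that is at most $1$ and is bounded below in terms of $m_1$ and $m_2$.

Using these four moves, we can follow a path through the chain while staying within distance $10$ of it in the coordinate $m_1h$. For large $m_1$, this keeps us inside $\bigcup\frac32D_i$. Every point of $\Gamma_u\cap D_\ell$ is thus reached from $D_0$ in a number of moves bounded independently of $K$, $F$, and $u$. We conclude that
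$$R=O\big(e^{-3bK}\big)\qquad\text{on }\Gamma_u\cap D_\ell,\quad|u|\le2\delta.\tag{11}$$

*Step 3: The thickness of the tube.* Let $J$ be the Jacobian of $(h,y):B_{r_3}\to\mathbb C^2$, which has no zeros. For $t\in W'$, the flow line of $(-\partial_2h,\partial_1h)$ through $\varphi(t)$ is embedded for times in $\Delta_\varepsilon$, where $\varepsilon$ is structural. The functions $h$ and $x$ are constant on it, so it misses $\varphi(\tau t)$. As in §3, Koebe's theorem gives
$$\{x(t)\}\times\{|Y-y(t)|<\varepsilon|J(t)|/4\}\subset F(B_{r_3}),\qquad|a(t)|\ge\varepsilon|J(t)|/4.$$

Hence $\log(4|a|/(\varepsilon|J|))$ is a nonnegative harmonic function on $W'$. By the formula for $E_2$, its value at $0$ is at most $(N+2)K$ for large $K$. By Harnack's inequality, it is bounded on $W$ by a structural multiple of $bK$. We also have $|a\circ\tau|\ge|a|/2$ on $W$ by (10). So there is a structural multiple $H\ge100b$ of $b$ such that
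$$\{x(t)\}\times\left\{|Y-y(\tau^jt)|\le e^{-(H-3)K}|a(t)|\right\}\subset F(B_{r_3})\qquad(t\in D_\ell,\ j=0,1).\tag{12}$$

*Step 4: The contradiction.* Set $v=|\zeta(t_*)|$ and $M=\frac14e^{m_1(2A+5/2)}$. Then $4M\le v\le e^{2m_1T_1}$. Since $b^2=e^{m_1(2A+2)}$ and $m_1$ is large, we have $M\ge10^7H^2$.

For large $m_1$, the function $\zeta=e^{m_1h}$ has an inverse branch from $\{|\zeta-iv|<v/2\}$ into $D_\ell$. Under this branch, $\tau$ becomes translation by $p$. By (11), Proposition 4.1 applies to $y$ as a function of $\zeta$, with $m=m_2$. By (12), the resulting compact set $\Sigma$ lies in $F(B_{r_3})$.

It follows from (R1) that $(0,0)\in F(B_{r_3})$. This is impossible, since $x=e^{m_2\zeta}$ has no zeros on $B_{r_3}$. ∎

## 6. A Stein long $\mathbb C^2$

For a bidisk $Q$ and $s>0$, let $\mathcal K(Q,s)$ be the family of embeddings $F:B_s\to Q$ with $|\det dF(0)|\ge s$. It is compact by the theorems of Montel and Hurwitz.

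*Proof of Theorem A.* Set $\rho_j=1-2^{-j}$ and $C_j=C_*(\rho_j,\rho_{j+1})$ for $j\ge1$. We construct bidisks $Q_j\subset P_j$, entire maps $\theta_j$, and embeddings $\Theta_j:\mathbb C^2\to\mathbb C^2$. Let $A_j$ be the first radius of $Q_j$, and write
$$\theta_{j,n}=\theta_{n-1}\circ\cdots\circ\theta_j,\qquad\Theta_{j,n}=\Theta_{n-1}\circ\cdots\circ\Theta_j,$$
with $\theta_{j,j}=\Theta_{j,j}=\mathrm{id}$. Let $Q_1$ be the unit bidisk. Given $Q_j$ and all earlier choices, we proceed as follows.

1. Set $\varepsilon_j=j^{-1}\min_{i\le j}\min_{Q_i}|\det d\theta_{i,j}|$, which lies in $(0,1]$. By compactness, choose $R_j\ge1$ so that
$$R_j\,\|d(z\circ F)(0)\|>2C_jA_j\qquad\text{for all }F\in\mathcal K(Q_j,\varepsilon_j).\tag{13}$$
2. Choose $0<s_j<\min(1/2,\varepsilon_j/R_j)$ and put $\mathcal K_j=\mathcal K(Q_j,s_j)$. If $j>1$, take $s_j$ so small that every map in $\theta_{j-1}\circ\mathcal K_{j-1}$ restricts to an element of $\mathcal K_j$.
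3. Choose a bidisk $P_j\supset Q_j$ that contains $\Theta_{i,j}(B_j)$ for all $i\le j$.
4. Apply Proposition 5.1 to $Q_j,P_j,\mathcal K_j$, with radii $\rho_j<\rho_{j+1}$ and $C'=C_{j+1}$. This gives $\theta_j$ and $A_{j+1}=A'$. Choose the second radius of $Q_{j+1}$ so that $\theta_j(P_j)\subset\operatorname{int}\frac14Q_{j+1}$.
5. Choose an embedding $\Theta_j$ close to $\theta_j$ on $P_j$, with $\Theta_j(P_j)\subset\frac14Q_{j+1}$. The required closeness is specified below.

Let $U_j=\operatorname{int}Q_j$ and $V_j=\frac12U_j$. Define $X$ to be the direct limit of the embeddings $\theta_j:U_j\to U_{j+1}$, with inclusions $\iota_j:U_j\to X$. The sets $\iota_j(V_j)$ increase and exhaust $X$.

*The surface $X$ is a long $\mathbb C^2$.* For $n\ge j$, we define $\gamma_{j,n}:\overline V_j\to U_j$ by
$$\theta_{j,n}\circ\gamma_{j,n}=\Theta_{j,n},$$
starting from $\gamma_{j,j}=\mathrm{id}$. The map $\theta_{j,n+1}$ embeds $U_j$, and $\theta_{j,n+1}\circ\gamma_{j,n}=\theta_n\circ\Theta_{j,n}$. So if $\Theta_n$ is close enough to $\theta_n$ on $P_n$, then $\gamma_{j,n+1}$ is defined and is as close as we like to $\gamma_{j,n}$ for each of the finitely many $j\le n$.

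We make the choices in (5) so that $\gamma_{j,n}$ converges uniformly to a map $\gamma_j$ very close to the identity. Then $\gamma_j$ embeds $V_j$ in $U_j$, and its image contains $\frac14Q_j$. The definition gives $\theta_j\circ\gamma_{j,n}=\gamma_{j+1,n}\circ\Theta_j$ for $n>j$, so in the limit
$$\iota_j\circ\gamma_j=\iota_{j+1}\circ\gamma_{j+1}\circ\Theta_j\qquad\text{on }V_j.$$

By choices (3) and (5), we have $\Theta_{j,n+1}(B_n)\subset V_{n+1}$ for $n\ge j$. The embeddings $\iota_{n+1}\circ\gamma_{n+1}\circ\Theta_{j,n+1}$ of the balls $B_n$ therefore fit together to give an embedding $\Psi_j:\mathbb C^2\to X$. These maps satisfy $\Psi_j=\Psi_{j+1}\circ\Theta_j$, so their images increase. Since $\Psi_j=\iota_j\circ\gamma_j$ on $V_j$, we have
$$\Psi_j(\mathbb C^2)\supset\iota_j(\tfrac14Q_j)\supset\iota_{j-1}(U_{j-1})\qquad(j>1).$$
Thus the images exhaust $X$.

*The surface $X$ is a Runge domain in $\mathbb C^2$.* By Theorem 2.1, each $\theta_j$ is a limit of automorphisms near $Q_j$. Starting with $\chi_1=\mathrm{id}$, we can therefore choose automorphisms $\chi_j$ of $\mathbb C^2$ with $\chi_{j+1}\circ\theta_j$ as close as we like to $\chi_j$ on $Q_j$. We arrange that $\chi_n\circ\iota_n^{-1}$ converges to a holomorphic map $\chi:X\to\mathbb C^2$ for which each $\chi_j^{-1}\circ\chi\circ\iota_j$ is very close to the identity on $U_j$.

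A map sufficiently close to the identity on $U_j$ embeds $V_j$ into $\frac34U_j$, and its inverse extends holomorphically to $\frac34U_j$. It is therefore a Runge embedding of $V_j$. Hence $\chi$ is injective, and $\Omega=\chi(X)$ is an increasing union of Runge images of open bidisks. It follows that $\Omega$ is Runge and pseudoconvex. Since $V_j$ contains an open ellipsoid that contains $\frac14Q_j$, the domain $\Omega$ is also exhausted by Runge images of balls.

*There is no Runge embedding $G:\mathbb C^2\to X$.* Suppose that $G$ is one. Choose $i$ with $G(\overline B_1)\subset\iota_i(U_i)$. By the definition of $\varepsilon_j$, the map $\iota_j^{-1}\circ G$ restricts to an element of $\mathcal K(Q_j,\varepsilon_j)$ for some large $j\ge i$. Fix this $j$ and put $\tilde G(t)=G(R_jt)$. By choice (2), the map $F_k=\iota_k^{-1}\circ\tilde G|_{B_{s_k}}$ belongs to $\mathcal K_k$ for every $k\ge j$.

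Choose $n>j$ with $\tilde G(\overline B_1)\subset\iota_n(U_n)$. Holomorphic functions on $U_n$ are limits of polynomials, so $\iota_n^{-1}\circ\tilde G$ extends $F_n$ to a Runge embedding $B_{\rho_n}\to\{|z|\le C_nA_n\}$.

We now descend. Suppose that $j\le k<n$ and that $F_{k+1}$ extends to a Runge embedding
$$B_{\rho_{k+1}}\to\{|z|\le C_{k+1}A_{k+1}\}.$$
This extension equals $\theta_k\circ F_k$ on $B_{s_k}$ by the identity theorem. Proposition 5.1(c) then extends $F_k$ to a Runge embedding $B_{\rho_k}\to\{|z|\le C_kA_k\}$.

When we reach $k=j$, Cauchy's estimate gives $\|d(z\circ F_j)(0)\|\le2C_jA_j$. This contradicts (13).

Thus no Runge subdomain of $\Omega$, including $\Omega$ itself, is biholomorphic to $\mathbb C^2$. In particular $\Omega\ne\mathbb C^2$, so the sets $\chi(\Psi_j(\mathbb C^2))$ that exhaust it are Fatou–Bieberbach domains. ∎

*Proof of Corollary B.* Every long $\mathbb C^2$ is Oka and diffeomorphic to $\mathbb R^4$ [BF16, §1]. A plurisubharmonic function that is bounded above is constant on each copy of $\mathbb C^2$, hence on $\Omega$. Finally, a Stein surface with the density property contains a Runge domain biholomorphic to $\mathbb C^2$, namely the basin of an attracting fixed point of an automorphism [Var00, Corollary 4.1]. Theorem A rules this out. ∎

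## References

[ADGWX26] S. An, Y.-H. Du, B. Guo, P.-C. Wang, and S.-Y. Xie, *Oka manifolds are ubiquitous*, arXiv:2610.10493.

[AL92] E. Andersén and L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992), 371–388.

[BF16] L. Boc Thaler and F. Forstnerič, *A long $\mathbb C^2$ without holomorphic functions*, Anal. PDE 9 (2016), 2031–2050.

[BFGK95] G. Buzzard, J. E. Fornæss, E. A. Gavosto, and S. G. Krantz, *The several complex variables problem list*, arXiv:math/9509202.

[BT26] L. Boc Thaler, *Complex structures of non-autonomous basins*, arXiv:2610.00627.

[FK22] F. Forstnerič and F. Kutzschebauch, *The first thirty years of Andersén–Lempert theory*, Anal. Math. 48 (2022), 489–544.

[For04] J. E. Fornæss, *Short $\mathbb C^k$*, Adv. Stud. Pure Math. 42 (2004), 95–108.

[HKR26] G. Huang, F. Kutzschebauch, and F. Rong, *Non-Runge Fatou–Bieberbach domains in Stein manifolds with the density property and non-tame families of Stein structures*, arXiv:2603.04903.

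[Hör90] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[RR88] J.-P. Rosay and W. Rudin, *Holomorphic maps from $\mathbb C^n$ to $\mathbb C^n$*, Trans. Amer. Math. Soc. 310 (1988), 47–86.

[Sto66] G. Stolzenberg, *On the analytic part of a Runge variety*, Math. Ann. 164 (1966), 286–290.

[Var00] D. Varolin, *The density property for complex manifolds and geometric structures II*, Internat. J. Math. 11 (2000), 837–847.

[Wol08] E. F. Wold, *A Fatou–Bieberbach domain in $\mathbb C^2$ which is not Runge*, Math. Ann. 340 (2008), 775–780.

[Wol10] E. F. Wold, *A long $\mathbb C^2$ which is not Stein*, Ark. Mat. 48 (2010), 207–210.
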